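# Clustering and the Limits of Local Algorithms in Random Constraint Satisfaction Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The failure of algorithms on random constraint satisfaction problems (CSPs) is commonly blamed on the geometry of the solution space. Overlap gap properties turn this belief into proofs of failure. Matching algorithms have been known mainly for dense models or in the limit of large degree. We prove a converse for every sparse random CSP, at every fixed clause size, alphabet size and density. Consider a bounded number of correlated instances, obtained from one another by exchanging blocks of clauses. We show that assignments of a given cost can be chosen for all of them, with nearby instances receiving nearby assignments, precisely when a local algorithm reaches that cost. The onset of this overlap gap and the limit of local algorithms are therefore the same threshold. The result covers $k$-SAT, Not-All-Equal SAT, XOR formulae, graph and hypergraph coloring, maximum cut and independent sets. Its main ingredient is a representation theorem that extracts a local algorithm from the mere existence of the assignments.

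## 1 Introduction

A random CSP has $n$ variables over a finite alphabet and $\alpha n$ clauses, each placed on $k$ random variables. In many such ensembles there is a wide range of densities $\alpha$ in which solutions exist but no efficient way of finding them is known. It is natural to look for a transition in the solution space that marks the beginning of this range.

Montanari, Restrepo and Tetali [MRT] studied two candidates, the clustering of solutions and the reconstruction threshold. For a large class of ensembles they showed that the two agree to leading order as $k\to\infty$. Reconstruction and the usual notion of clustering describe a uniformly random solution, however, and an algorithm need not find a typical one. The overlap gap property [GS, Gam] is a form of clustering that constrains all solutions, and it provably defeats local algorithms.

This paper supplies the missing implication. For a natural ensemble version of the overlap gap property, *local algorithms fail only when there is a gap*. The statement is exact and involves no limit in $k$ or $\alpha$.

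### 1.1 Related work

The cavity method predicts the clustering and reconstruction thresholds of the uniform measure [KMRSZ]. Achlioptas and Coja-Oghlan [AC] proved that shattering occurs asymptotically where the known algorithms stop. Galanis and Zhang [GZ] recently showed that colorings can even be sampled up to that asymptotic density. On the other hand, biasing the measure is predicted to move the transition [BRS], and coupled replicas have been proposed as a way of detecting accessible solutions [Bal].

Gamarnik and Sudan [GS] used an overlap gap to show that local algorithms, in the sense of [HLS], do not find maximum independent sets. Correlated instances entered this argument in [CGPR]. Gaps involving many solutions give the right constant for independent sets as the degree diverges [RV, Wei]. For $k$-SAT with large $k$ they locate the threshold within a factor of about $4.911$ [BH]; see also [HS2].

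For mean field spin glasses, the algorithms of [Sub, Mon, AMS] are matched by the branching overlap gap property of Huang and Sellke [HS1]. That correspondence transfers to sparse CSPs with even predicates as $\alpha\to\infty$ [JMSS, CHM]. In each of these cases the algorithm and the obstruction are analyzed separately, and the two answers are seen to agree. To our knowledge no general converse was known at bounded degree, where neither quantity has been computed.

### 1.2 Summary of contributions

**(a)** For every sparse ensemble, the overlap gap appears exactly at the least cost attainable by local algorithms (Theorem 3.1). No symmetry or convexity is assumed. For satisfiability problems this gives a single critical density (Corollary 3.3).

**(b)** We prove an inequality between the cost of an arbitrary family of assignments and its discontinuity (Theorem 3.2). It expresses the algorithmic threshold as a limit of ground state energies.

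**(c)** As a consequence for a single instance, an essentially unique optimum can always be approximated in value by a local algorithm (Corollary 3.4).

We do not evaluate the threshold numerically. Our algorithms reach the target cost up to an arbitrarily small error per variable, so they may leave a small fraction of clauses violated. Our gap is indexed by a product of finite sets, and we do not know whether pairs or trees of instances would suffice.

Section 2 gives the definitions and Section 3 the results. Sections 4 and 5 contain the two main steps, and Section 6 combines them. Routine estimates on random instances are in Appendix A.

## 2 Definitions

*CSP ensemble.* Fix $q,k\ge2$, $\alpha>0$, a finitely supported distribution $p$ on cost functions $\varphi:[q]^k\to[0,1]$, and a function $\varphi_0:[q]\to[0,1]$. A random clause $a$ consists of $\varphi_a\sim p$ and independent uniform variables $a_1,\dots,a_k\in[n]$. An instance $G$ is a list of $m=\lfloor\alpha n\rfloor$ independent clauses. The *energy* of $x\in[q]^n$ is
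$$H_G(x)=\frac1n\sum_{a\in G}\varphi_a(x_{a_1},\dots,x_{a_k})+\frac1n\sum_v\varphi_0(x_v).$$
In a *satisfiability ensemble*, $\varphi_0=0$ and $\varphi_a$ is the indicator that $a$ is violated. We write $d$ for normalized Hamming distance, and w.h.p. means with probability tending to one as $n\to\infty$.

*Fractional assignments.* Identify $[q]$ with the vertices of the probability simplex $\Delta\subset\mathbb R^q$, and extend all cost functions multilinearly. Norms are Euclidean, and $\deg v$ counts the occurrences of $v$. W.h.p.
$$\frac1n\sum_v(1+\deg v)^2\le(2+k\alpha)^2. \tag{2.1}$$
Put $C_0=\sqrt q\,(2+k\alpha)$. Under (2.1), all $y,y'\in\Delta^n$ satisfy
$$|H_G(y)-H_G(y')|\le\frac{\sqrt q}{n}\sum_v(1+\deg v)\|y_v-y'_v\|\le C_0\frac{\|y-y'\|}{\sqrt n}. \tag{2.2}$$

*Balls.* The distance between two variables is the least number of clauses on a path joining them in the factor graph. For $r\ge1$, let $V_r(S)$ be the set of variables at distance less than $r$ from the set $S$. For a clause $a$ we write $V_r(a)=V_r(\{a_1,\dots,a_k\})$. The ball $B_r(v)$ is the sub-instance, rooted at $v$, formed by the clauses that contain a variable of $V_r(v)$.

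*Tree ensemble and local algorithms.* The local limit of $G$ is a Galton–Watson factor tree $\mathbf T=\mathbf T(\alpha)$ with root $o$. For each position $s\in[k]$ and each $\varphi$, every variable has $\mathrm{Poisson}(\alpha p(\varphi))$ child clauses with cost $\varphi$ in which it occupies position $s$.

Give all variables and clauses independent uniform labels in $[0,1]$. A *local algorithm* of radius $r$ computes $x_v$ from the labeled ball $B_r(v)$ by a measurable, isomorphism invariant rule. Its energy is the expectation on $\mathbf T$ of
$$\varphi_0(x_o)+\sum_{a:\,a_1=o}\varphi_a(x_{a_1},\dots,x_{a_k}). \tag{2.3}$$
When it is run on $G$, the energy of its output converges in probability to this number. Let $e_{\rm loc}=e_{\rm loc}(\alpha)$ be the infimum over all radii and rules. Every rule can be approximated by one given by a finite table, so any energy above $e_{\rm loc}$ is reached in linear time.

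*Hybrid instances.* Fix integers $K,L$ that do not depend on $n$. Divide the $m$ clause positions into $L$ *blocks* whose sizes differ by at most one. Draw $K$ independent instances, so that each block has $K$ *versions*. The resulting $Km$ clauses form the *pool*, and each of them belongs to a definite block and version.

For $\omega\in\Omega=[K]^L$, the *hybrid* $G^\omega$ uses version $\omega_j$ of block $j$. Each hybrid is distributed as $G$. We use $\mathbb E$ and $\mathbb P$ for averages over a uniform $\omega$ and over auxiliary randomness, *with the pool held fixed*. The phrase "for large $L$ and $K$" means for all $L\ge L_0$ and all $K\ge K_0(L)$.

*Overlap gap.* A *family* is a choice of $x^\omega\in[q]^n$ for each $\omega\in\Omega$. It may depend on the entire pool in any way. Its energy is $\max_\omega H_{G^\omega}(x^\omega)$. It is *$(\eta,\delta)$-continuous* if
$$d(\omega,\omega')\le\eta\quad\Longrightarrow\quad d(x^\omega,x^{\omega'})\le\delta .$$
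The ensemble has an *overlap gap at energy $e$* if there is $\delta>0$ with the following property. For every $\eta>0$ there are $K,L$ such that w.h.p. no $(\eta,\delta)$-continuous family has energy at most $e$.

Thus a gap forces the assignment to jump by $\delta n$ somewhere, however small the changes in the instance. As with other ensemble overlap gaps, this forbids a pattern of distances among boundedly many assignments. Correlated pairs, interpolation paths and ultrametric trees of instances all embed in sets of hybrids.

## 3 Main results

### 3.1 The two thresholds coincide

**Theorem 3.1.** *Every ensemble has an overlap gap at each $e<e_{\rm loc}$, and at no $e>e_{\rm loc}$. More precisely:*

**(a)** *Let $e>e_{\rm loc}$ and $\delta>0$. There is $\eta>0$ such that, for all $K,L$, w.h.p. an $(\eta,\delta)$-continuous family of energy at most $e$ exists.*

**(b)** *Let $e<e_{\rm loc}$ and $\delta=(e_{\rm loc}-e)^2/(16C_0^2)$. For every $\eta>0$ and for large $L$ and $K$, such a family exists with probability at most $\exp(-cn)$. Here $c>0$ does not depend on $n$, and $n$ is sufficiently large.*

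Part (a) is the familiar direction. Part (b) is the converse: if continuous families exist, even with probability $\exp(-o(n))$, then a linear time algorithm does essentially as well. It follows from the next inequality.

**Theorem 3.2.** *Let $\varepsilon,\eta\in(0,1)$, and obtain $\tilde\omega$ from $\omega$ by resampling each coordinate independently with probability $\eta$. For large $L$ and $K$, w.h.p. every family satisfies*
$$\mathbb E\,H_{G^\omega}(x^\omega)\ \ge\ e_{\rm loc}-\varepsilon-C_0\sqrt{2\,\mathbb E\,d(x^\omega,x^{\tilde\omega})}.$$

In the language of statistical mechanics, take one replica for each hybrid and couple the replicas with strength $\lambda$. The ground state energy is
$$\min_{(x^\omega)}\ \big\{\mathbb E\,H_{G^\omega}(x^\omega)+\lambda\,\mathbb E\,d(x^\omega,x^{\tilde\omega})\big\}.$$
By Theorem 3.2 it is at least $e_{\rm loc}-\varepsilon-C_0^2/(2\lambda)$. By Theorem 3.1(a) it is at most $e_{\rm loc}+\varepsilon$ when $\eta$ is small in terms of $\lambda,\varepsilon$ and $L$ is large. The algorithmic threshold is therefore an equilibrium quantity of the coupled system.

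**Corollary 3.3.** *For a satisfiability ensemble, let $\alpha_{\rm loc}=\sup\{\alpha:e_{\rm loc}(\alpha)=0\}$, with $\sup\emptyset=0$.*

- *If $\alpha<\alpha_{\rm loc}$, there is no overlap gap at any positive energy, and local algorithms violate an arbitrarily small fraction of the clauses.*
- *If $\alpha>\alpha_{\rm loc}$, there is an overlap gap at some positive energy, and every local algorithm violates a fraction of the clauses that is bounded away from zero.*

The last result concerns one instance. Its hypothesis is the asymptotic essential uniqueness property introduced by Aldous [Ald2] for the assignment problem.

**Corollary 3.4.** *Let $u_v:[q]\to[0,\kappa]$ be external fields independent of $G$, and put $H_G^u(x)=H_G(x)+n^{-1}\sum_vu_v(x_v)$. Suppose that for every $\delta>0$ there is $\varepsilon>0$ such that w.h.p. any two assignments within $\varepsilon$ of the minimum of $H^u_G$ are at distance at most $\delta$. Then*
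$$e_{\rm loc}\le\liminf_{n\to\infty}\mathbf E\min_xH_G(x)+\kappa,$$
*where $\mathbf E$ is expectation over $G$.*

**Example: satisfiability and coloring.** Corollary 3.3 applies for every $k$ to hypergraph 2-coloring, Not-All-Equal $k$-SAT and $k$-XOR, and for every $q$ to graph $q$-coloring. It also applies to $k$-SAT, which is excluded from [MRT] by their balance condition. It makes no claim about non-local methods such as Gaussian elimination.

**Example: independent sets.** Take $q=k=2$, $\varphi=\mathbb I(x_1=x_2=1)$ and $\varphi_0=\mathbb I(x\ne1)$. Then $1-e_{\rm loc}$ is the supremum of the densities of independent sets found by local algorithms at average degree $2\alpha$. The agreement between algorithms and overlap gaps, known to leading order for large degree [RV, Wei], is exact at every degree for the gap defined here.

**Example: maximum cut.** Take $q=k=2$, $\varphi=\mathbb I(x_1=x_2)$ and $\varphi_0=0$. At any fixed degree, local algorithms find asymptotically maximum cuts if and only if there is no overlap gap above the ground state energy.

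### 3.2 General strategy

A family is far from being an algorithm. It is defined on only $K^L$ instances, and $x^\omega$ may depend on clauses that do not occur in $G^\omega$. We remove this freedom in three steps.

**(1)** Averaging over $\tilde\omega$ turns the family into a map $f:\Omega\to\Delta^n$ of bounded total influence.

**(2)** We replace $f$ by a map in which each variable looks only at a ball of bounded radius in $G^\omega$ (Section 4). The variable may still use the identities of the pool clauses that it sees, and hence the result of any computation on the pool.

**(3)** We show that these identities can be simulated by independent random labels (Section 5). A ball in a random hybrid is close to a uniformly random embedding of a tree in the pool. The pool is an expander of large degree, and any bounded amount of information about such an embedding can be generated from independent variables attached to subtrees.

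## 4 From stable maps to maps that are local in the pool

Let $\omega'$ be an independent copy of $\omega$, and let $\omega^{(j)}$ be $\omega$ with coordinate $j$ replaced by $\omega'_j$. The *total influence* of $f:\Omega\to\Delta^n$ is
$$\operatorname{Inf}(f)=\frac1n\sum_{j=1}^L\mathbb E\|f(\omega)-f(\omega^{(j)})\|^2 .$$
A map $F:\Omega\to\Delta^n$ is *$R$-local in the pool* if $F_v(\omega)$ depends only on the set of pool clauses that form $B_R(v)$ in $G^\omega$. This is the form of locality used in the supported model of distributed computing [SS].

**Proposition 4.1.** *For all $D,\varepsilon>0$ there is $R$ such that, for large $L$ and $K$, the following holds w.h.p. For every $f$ with $\operatorname{Inf}(f)\le D$ there is a map $F$, $R$-local in the pool, with*
$$\mathbb E\,H_{G^\omega}(F(\omega))\le\mathbb E\,H_{G^\omega}(f(\omega))+\varepsilon .$$

Each variable will complete its ball to a full hybrid and evaluate $f$ there. Neighbors must choose almost the same completion. We arrange this by consistent sampling from a shared random order, as in [Bro].

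A version of a block *meets* a set $A$ of variables if one of its clauses contains a variable of $A$, and *avoids* $A$ otherwise. Independently for each block, order its $K$ versions uniformly at random. Define $\omega[A]\in\Omega$ by
$$\omega[A]_j=\begin{cases}\omega_j&\text{if version }\omega_j\text{ of block }j\text{ meets }A,\\ \text{the first version of block }j\text{ that avoids }A&\text{otherwise.}\end{cases}$$
Call $A$ *thin* if at least $K/2$ versions of every block avoid it. All distances below are measured in $G^\omega$, and $S_r(v)=V_{r+1}(v)\setminus V_r(v)$.

**Lemma 4.2.** **(a)** *Fix $S\subseteq[n]$ and $r\ge 1$, and let $V=V_r(S)$. Then $\omega[V]$ is uniform on $\Omega$. The hybrids $G^\omega$ and $G^{\omega[V]}$ have the same clauses meeting $V$.*

**(b)** *Fix $v$ and $r\ge1$, and let $V=V_r(v)$. Choose a uniformly random occurrence of $v$ in $G^\omega$, let $a$ be its clause, and put $V'=V_r(a)$. If $v$ is isolated, put $V'=V$. Then every $g:\Omega\to\mathbb R^q$ satisfies*
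$$\mathbb E\big[\mathbb I(V\text{ thin})\,\|g(\omega[V])-g(\omega[V'])\|^2\big]\le2\sum_j\mathbb E\big[\mathbb I(\omega_j\text{ or }\omega'_j\text{ meets }S_r(v))\,\|g(\omega)-g(\omega^{(j)})\|^2\big].$$

*Proof.* (a) Call $j$ *free* if $\omega_j$ avoids $V$, and let $A_j$ be the set of versions of block $j$ that avoid $V$. The *cell* of $\omega$ is the product set obtained by letting each free coordinate range over $A_j$ and fixing the others.

All hybrids in this cell have the same clauses meeting $V$. Breadth first search from $S$ then shows that they have the same sets $V_r(S)$ and $V_{r+1}(S)$. Hence the cells partition $\Omega$. Given $\omega$, the point $\omega[V]$ is uniform in the cell of $\omega$, which proves (a).

(b) We have $V\subseteq V'\subseteq V\cup S_r(v)$. Every clause on a path of length less than $r$ starting at a variable of $a$ meets $V$. So $V'$ is determined by $a$ and the cell. Condition on both, and put $y=\omega[V]$ and $z=\omega[V']$. These agree at coordinates that are not free, and the pairs $(y_j,z_j)$ at free coordinates are independent.

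For a free $j$, let $A_j'\subseteq A_j$ be the set of versions that avoid $V'$. The variables $y_j$ and $\omega_j$ are independent and uniform on $A_j$. There are three cases.

- If $\omega_j\notin A'_j$, then $z_j=\omega_j$.
- If $\omega_j\in A'_j$ and $y_j\notin A'_j$, then $z_j$ is conditionally uniform on $A'_j$.
- If both lie in $A'_j$, then $z_j=y_j$.

Thus $(y_j,z_j)$ is distributed as two independent uniform elements of $A_j$, with the second replaced by the first when both lie in $A'_j$. In particular the pair is exchangeable.

We now use Enflo's inequality [Enf]. For a function $\psi$ of a uniform $s\in\{-1,1\}^L$, with $s^{\oplus j}$ denoting a flip of coordinate $j$,
$$\mathbb E\|\psi(s)-\psi(-s)\|^2=4\sum_{|Q|\text{ odd}}\|\hat\psi_Q\|^2\le4\sum_Q|Q|\,\|\hat\psi_Q\|^2=\sum_j\mathbb E\|\psi(s)-\psi(s^{\oplus j})\|^2 .$$
Applying this conditionally on the unordered pairs $\{y_j,z_j\}$ gives
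$$\mathbb E\|g(y)-g(z)\|^2\le\sum_j\mathbb E\|g(y)-g(y_1,\dots,z_j,\dots,y_L)\|^2 .$$
Given $y$, the variable $z_j$ takes a value $i\ne y_j$ only if $y_j$ or $i$ meets $S_r(v)$. It does so with probability at most $1/|A_j|$, which is at most $2/K$ when $V$ is thin. Finally, $y$ is uniform in the cell, and $S_r(v)$ is constant on the cell. Averaging over cells proves (b). $\square$

*Proof of Proposition 4.1.* Choose $r$ uniformly from $\{1,\dots,R\}$ and set
$$F_v(\omega)=f_v(\omega[V_r(v)]).$$
For fixed $r$ and fixed orders, this map is $R$-local in the pool.

By Lemma 4.2(a), $\mathbb E\varphi_0(F_v)=\mathbb E\varphi_0(f_v)$. The same lemma gives, for each pool clause $a$,
$$\mathbb E\big[\mathbb I(a\in G^\omega)\,\varphi_a(f(\omega[V_r(a)]))\big]=\mathbb E\big[\mathbb I(a\in G^\omega)\,\varphi_a(f(\omega))\big],$$
where $\varphi_a$ reads the coordinates $a_1,\dots,a_k$.

Let $X_v=\|f_v(\omega[V])-f_v(\omega[V'])\|$, with $V,V'$ as in Lemma 4.2(b). By these identities, the Cauchy–Schwarz inequality and (2.1),
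$$\mathbb E H_{G^\omega}(F)-\mathbb E H_{G^\omega}(f)\le\frac{\sqrt q}n\sum_v\mathbb E[\deg(v)X_v]\le C_0\Big(\frac1n\sum_v\mathbb E X_v^2\Big)^{1/2}. \tag{4.1}$$

Consider the clauses of $G^\omega\cup G^{\omega'}$ that meet $V_{R+1}(v)$. Let $b(v)$ be the number of blocks represented among them, and call $v$ *crowded* if two of them lie in the same block. Put
$$\beta_1=\frac1n\sum_v\mathbb P(V_R(v)\text{ is not thin}),\qquad\beta_2=\frac1n\sum_v\mathbb E[b(v)\,\mathbb I(v\text{ crowded})]. \tag{4.2}$$

If $v$ is not crowded, then for each $j$ the versions $\omega_j,\omega'_j$ together meet at most $k$ of the disjoint spheres $S_1(v),\dots,S_R(v)$. If $v$ is crowded, at most $b(v)$ blocks contribute to the bound in Lemma 4.2(b). Squared distances in $\Delta$ are at most $2$. Averaging that bound over $r$ and $v$ therefore gives
$$\frac1n\sum_v\mathbb E X_v^2\le2\beta_1+\frac{2kD}{R}+4\beta_2 .$$
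Choose $R$ so that the middle term is at most $\varepsilon^2/(2C_0^2)$. By Lemma A.2(a), the other two terms together satisfy the same bound w.h.p. for large $L$ and $K$, on an event that does not involve $f$. Then (4.1) is at most $\varepsilon$. Some choice of $r$ and of the orders does at least as well as the average. $\square$

## 5 From the pool to the tree

In this section we show that knowing the pool is of no use to a local rule.

**Proposition 5.1.** *Fix $R$ and $\varepsilon>0$. For large $L$ and $K$, w.h.p. every map $F$ that is $R$-local in the pool satisfies*
$$\mathbb E\,H_{G^\omega}(F(\omega))\ge e_{\rm loc}-\varepsilon .$$

### 5.1 Patterns

The *type* of a pool clause is the pair consisting of its block and its cost function. The version is not part of the type.

A *pattern* is a finite connected factor tree whose clauses carry types with pairwise distinct blocks. A single variable counts as a pattern. A *subpattern* $J\subseteq U$ is either a single variable of $U$ or a connected set of its clauses together with their variables.

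For fixed $L$ there are finitely many patterns up to isomorphism. Because blocks are distinct and the variables of a clause are ordered, a pattern has no nontrivial automorphism. For the same reason, two different subpatterns of $U$ that contain clauses are never isomorphic.

A *copy* of $U$ is a map $\pi$ from its variables to $[n]$ and from its clauses to the pool that preserves types and positions. It need not be injective. Let $\operatorname{Hom}(U)$ be the set of copies, and let $\mathbb E_U$ denote the uniform average over this set.

For $I\subseteq U$, the *random extension* of a copy of $I$ places the remaining clauses of $U$ one at a time, moving away from $I$. Each is chosen uniformly among the pool clauses of the right type that have the already placed variable in the right position. The extension fails if there is no candidate.

The pool is *$\theta$-regular* if every pattern has a copy and the following two conditions hold.

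**(R1)** For all patterns $I\subseteq U$, the random extension of a uniform copy of $I$ is within total variation $\theta$ of a uniform copy of $U$.

**(R2)** For each type and all $g_1,\dots,g_k:[n]\to[0,1]$, the average of $\prod_sg_s(a_s)$ over pool clauses $a$ of that type is within $\theta$ of $\prod_s\bar g_s$. Here $\bar g=n^{-1}\sum_vg(v)$.

List the patterns as $I_0,I_1,\dots,I_N$ in nondecreasing order of their number of clauses, so that $I_0$ is the single variable. A pattern isomorphic to $I_s$ has *index* $s$.

A *marking of level $t$* with finite alphabet $A$ is a collection of maps $h_s:\operatorname{Hom}(I_s)\to A$ for $s\le t$. Given a copy $\pi$ of $U$, it assigns a mark $h(\pi|_J)$ to every $J\subseteq U$ of index at most $t$.

A *model of level $t$* is a collection of measurable maps $\hat h_s$ with values in $A$, for $s\le t$. The arguments of $\hat h_s$ are numbers in $[0,1]$ indexed by the subpatterns of $I_s$. Given independent uniform variables $(\xi_J)_{J\subseteq U}$, it assigns to each $J$ of index $s\le t$ the mark
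$$\hat h(J)=\hat h_s\big((\xi_{J'})_{J'\subseteq J}\big).$$

The next lemma is a sparse, tree-indexed relative of the Aldous–Hoover representation [Ald1] and of hypergraph limits [ES]. Its proof uses the energy increment argument of Frieze and Kannan [FK].

**Lemma 5.2.** *For all $L,t,A$ and $\varepsilon>0$ there is $\theta>0$ with the following property. In a $\theta$-regular pool, every marking $h$ of level $t$ has a model $\hat h$ such that, for every pattern $U$ and a uniform copy $\pi$ of $U$, the laws of*
$$\big(h(\pi|_J)\big)_J\qquad\text{and}\qquad\big(\hat h(J)\big)_J$$
*are within total variation $\varepsilon$. Here $J$ ranges over the subpatterns of $U$ of index at most $t$.*

*Proof.* Let $b$ bound the number of subpatterns of any pattern. We use induction on $t$, for all $A$ and $\varepsilon$ at once.

*Level zero.* We claim that, for a pattern $U$ with $c$ clauses and functions $g_w:[n]\to[0,1]$ indexed by its variables,
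$$\Big|\mathbb E_U\prod_wg_w(\pi(w))-\prod_w\bar g_w\Big|\le3c\,\theta. \tag{5.1}$$
This is trivial for $c=0$. Otherwise, write $U$ as the union of a clause $a$ and a subpattern $U'$ that shares exactly one variable $u$ with it. Let $g(v)$ be the expectation of $\prod_{w\in U'}g_w(\pi(w))$ under the random extension of $u\mapsto v$ to $U'$, counting failure as zero. We make three approximations, each with error at most $\theta$.

- By (R1) for $a\subseteq U$, the expectation in (5.1) is close to the average of $g(\pi(u))\prod_{w\in a\setminus u}g_w(\pi(w))$ over copies of $a$.
- By (R2), that average is close to $\bar g\prod_{w\in a\setminus u}\bar g_w$.
- By (R1) for $u\subseteq U'$, $\bar g$ is close to $\mathbb E_{U'}\prod_{w\in U'}g_w(\pi(w))$.

Induction on $c$ proves (5.1). Now take the $g_w$ to be indicators of marks. The marks are then within total variation $3L\theta|A|^b$ of independent samples of $h_0(v)$, with $v$ uniform. Let $\hat h_0$ generate one such sample.

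*Inductive step.* Write $I=I_t$ with $t\ge1$, and put $\gamma=\varepsilon/(4|A|^b)$. For $g:\operatorname{Hom}(I)\to\mathbb R$ define
$$\|g\|_\square=\max\Big|\mathbb E_I\,g(\pi)\prod_{J\subsetneq I}g_J(\pi|_J)\Big|,$$
where the maximum is over functions $g_J:\operatorname{Hom}(J)\to[0,1]$. By multilinearity it is attained at indicators. Every proper subpattern of $I$ has index less than $t$.

Let $h'$ be a marking of level $t-1$ that refines $h_0,\dots,h_{t-1}$. For $c\in A$, let $P_c(\pi)$ be the conditional probability under $\mathbb E_I$ that $h_t=c$, given the marks $(h'(\pi|_J))_{J\subsetneq I}$. We claim that $h'$ can be chosen so that
$$\|\mathbb I(h_t=c)-P_c\|_\square\le\gamma\qquad\text{for all }c\in A. \tag{5.2}$$

Start from $h'=(h_0,\dots,h_{t-1})$. If (5.2) fails for some $c$, append each maximizing indicator $g_J$ to the mark of the corresponding index. Their product becomes a function of the new marks. So the new conditional probability differs from $P_c$ by more than $\gamma$ in $L^2$, and $\sum_c\mathbb E_IP_c^2$ increases by more than $\gamma^2$. This sum is at most one, so the process stops within $\gamma^{-2}$ rounds. The final alphabet can be taken to be $A'=A\times\{0,1\}^{b\lceil\gamma^{-2}\rceil}$, which does not depend on the pool.

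Now suppose $U$ contains $I$. It does so only once. No other $J\subseteq U$ of index at most $t$ contains $I$, since such a $J$ has at most as many clauses. Fix marks $(c_J)$ and consider
$$\mathbb E_U\Big[\big(\mathbb I(h_t(\pi|_I)=c_I)-P_{c_I}(\pi|_I)\big)\prod_{J\ne I}\mathbb I\big(h(\pi|_J)=c_J\big)\Big]. \tag{5.3}$$
By (R1), at a cost of $2\theta$ we may generate $\pi$ by random extension from $I$, setting the product to zero on failure.

Realize the extension using independent uniform numbers $\zeta_a\in(0,1]$. If there are $D$ candidates for clause $a$, take number $\lceil\zeta_aD\rceil$ in a fixed order. Condition on all the $\zeta_a$. The image of any node outside $I$ is now a function of the image of the nearest variable of $I$. Consequently:

- if $J$ intersects $I$, then $\pi|_J$ is a function of $\pi|_{J\cap I}$, and $J\cap I$ is a proper subpattern of $I$;
- if $J$ is disjoint from $I$, then $\pi|_J$ is a function of the image of one variable of $I$.

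Set a factor to zero when one of the images it needs is undefined. The product in (5.3) then has the form allowed in $\|\cdot\|_\square$. So (5.3) is at most $\gamma+2\theta$ in absolute value.

Take $\theta\le\gamma/2$ and sum over $(c_J)$. We find that replacing the mark of $I$ by a fresh sample from $(P_c)_{c\in A}$ changes the joint law of all the marks by at most $\varepsilon/2$. After this replacement, the marks are obtained from the marks $h'(\pi|_J)$ by a fixed Markov kernel.

By induction, for small enough $\theta$ the marking $h'$ has a model $\hat h'$ with error $\varepsilon/2$. For $s<t$, let $\hat h_s$ be the $A$-component of $\hat h'_s$. Let $\hat h_t$ use $\xi_I$ to sample from $(P_c)$, evaluated at the marks $(\hat h'(J))_{J\subsetneq I}$. On vectors of marks that never occur in the pool, define $(P_c)$ arbitrarily.

No other mark of index at most $t$ uses $\xi_I$, so this applies the same kernel. The total error is at most $\varepsilon$. Patterns that do not contain $I$ are covered directly by the inductive hypothesis. $\square$

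### 5.2 The local algorithm

We compare two ways of producing a rooted pattern $U$ together with a copy $\pi$.

**(E1)** Choose $\omega$ and $v$ uniformly. Let $U$ be the typed ball $B_{R+1}(v)$ of $G^\omega$, and let $\pi$ be its inclusion in the pool.

**(E2)** Give the clauses of $\mathbf T$ independent uniform blocks in $[L]$. Let $U=B_{R+1}(o)$, and let $\pi$ be a uniform copy of $U$.

Each experiment returns a failure symbol if its ball is not a pattern.

*Proof of Proposition 5.1.* By (2.2), at a cost of $\varepsilon/2$ we may assume that $F_v$ takes values in a finite set $\Delta_0\subset\Delta$ that does not depend on $n,K,L$. Write $F_v(\omega)=\mathsf F(v,B_R(v))$, and extend $\mathsf F$ arbitrarily to all pairs consisting of a variable and a set of pool clauses. Define a marking of level $N$ by
$$h_s(\pi)=\big(\mathsf F(\pi(u),\pi(I_s))\big)_{u\text{ a variable of }I_s}.$$
Its alphabet depends only on $\Delta_0$, $k$ and $L$.

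Let $\gamma=\varepsilon^2/(8(2+k\alpha)^2)$. By Lemma A.2(b), for large $L$ and $K$ the experiments (E1) and (E2) are w.h.p. within total variation $\gamma$. By Lemmas A.1 and 5.2, after increasing $K_0(L)$, w.h.p. every marking with this alphabet has a model with error $\gamma$. Let $\hat h$ be such a model for $h$.

We use $\hat h$ to define a local algorithm on $\mathbf T$.

1. From the label of each clause, extract a uniform block and $N$ independent uniform numbers. From the label of each variable, extract two independent uniform numbers.
2. If $J\subseteq\mathbf T$ is a pattern of index $s\ge1$, let $\xi_J$ be the $s$-th number of its clause with the smallest block. If $J$ is a variable, let $\xi_J$ be its first number.
3. If $B_R(u)$ is a pattern, let $y_u\in\Delta_0$ be the $u$-component of $\hat h(B_R(u))$. Otherwise, or if there is no such component, let $y_u$ be a fixed element of $\Delta_0$.
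4. Sample $x_u$ from $y_u$ using the second number of $u$.

This is a rule of radius $R$, so its energy is at least $e_{\rm loc}$. By multilinearity, its energy is the mean of the quantity $Y$ obtained by substituting $y$ for $x$ in (2.3).

Suppose $U=B_{R+1}(o)$ is a pattern. Its subpatterns that contain clauses have distinct indices, so the variables $(\xi_J)_{J\subseteq U}$ are independent. Moreover, $Y$ is determined by $U$ and the marks of the balls $B_R(u)\subseteq U$ with $u$ at distance at most one from $o$.

Replace these marks first by the marks $h(\pi|_J)$ from (E2), and then by those from (E1). Each replacement costs at most $\gamma$ in total variation. After both, $Y$ has become
$$Y'=\varphi_0(F_v(\omega))+\sum_{a\in G^\omega:\,a_1=v}\varphi_a(F(\omega)),$$
whose mean is $\mathbb E H_{G^\omega}(F(\omega))$.

So $Y$ and $Y'$ can be coupled to agree with probability at least $1-2\gamma$. Since $Y'\ge0$ and $0\le Y\le1+\deg o$, the Cauchy–Schwarz inequality gives
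$$e_{\rm loc}\le\mathbb E Y\le\mathbb E Y'+(2+k\alpha)\sqrt{2\gamma}=\mathbb E Y'+\varepsilon/2 .\qquad\square$$

## 6 Conclusion of the proofs

*Proof of Theorem 3.2.* Given a family, put $f(\omega)=\mathbb E[x^{\tilde\omega}\mid\omega]\in\Delta^n$. By Jensen's inequality,
$$\mathbb E\|f(\omega)-x^\omega\|^2\le2n\,\mathbb E\,d(x^\omega,x^{\tilde\omega}).$$
Hence (2.2) yields
$$\mathbb E H_{G^\omega}(f(\omega))\le\mathbb E H_{G^\omega}(x^\omega)+C_0\sqrt{2\,\mathbb E\,d(x^\omega,x^{\tilde\omega})}.$$

Let $x=\sum_{Q\subseteq[L]}x_Q$ be the Hoeffding decomposition of the map $\omega\mapsto x^\omega$. Then $f=\sum_Q(1-\eta)^{|Q|}x_Q$ and $\sum_Q\mathbb E\|x_Q\|^2=n$. Therefore
$$\operatorname{Inf}(f)=\frac2n\sum_Q|Q|(1-\eta)^{2|Q|}\,\mathbb E\|x_Q\|^2\le\frac1\eta .$$
Apply Proposition 4.1 with $D=1/\eta$, and then Proposition 5.1, each with error $\varepsilon/2$. They give $\mathbb E H_{G^\omega}(f(\omega))\ge e_{\rm loc}-\varepsilon$ for all families simultaneously. $\square$

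*Proof of Theorem 3.1.* (a) Take a local algorithm of energy less than $e$, and let $r$ be its radius. Label all variables and pool clauses once, and let $x^\omega$ be the output on $G^\omega$. W.h.p. all $K^L$ outputs have energy at most $e$.

If $x^\omega_v\ne x^{\omega'}_v$, then the ball $B_r(v)$ of $G^\omega\cup G^{\omega'}$ contains a clause from a block on which $\omega$ and $\omega'$ differ. Let $M$ be the expected number of clauses in the ball of radius $r$ in $\mathbf T(2\alpha)$. By (A.1), when $d(\omega,\omega')\le\eta$, the fraction of such $v$ is w.h.p. at most $M\eta+o(1)$. Take $\eta=\delta/(2M)$.

(b) We may assume $\eta<1$. Put $g=e_{\rm loc}-e$, and let $Z$ be the least energy of an $(\eta,\delta)$-continuous family. Apply Theorem 3.2 with error $g/4$ and resampling probability $\eta/2$.

For large $L$ we have $\mathbb P(d(\omega,\tilde\omega)>\eta)\le\delta$. Every continuous family then satisfies $\mathbb E\,d(x^\omega,x^{\tilde\omega})\le2\delta$. So w.h.p.
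$$Z\ge e_{\rm loc}-g/4-2C_0\sqrt\delta=e+g/4 .$$
The set of continuous families does not depend on the pool. Changing one of the $Km$ independent pool clauses therefore changes $Z$ by at most $1/n$. By the bounded differences inequality, the mean of $Z$ is eventually at least $e+g/5$, and the probability that $Z\le e$ is exponentially small. $\square$

*Proof of Corollary 3.3.* In view of Theorem 3.1, it is enough to show that $e_{\rm loc}(\alpha)$ is nondecreasing. Let $\alpha'<\alpha$. Each variable of $\mathbf T(\alpha')$ can use its label to generate extra child clauses at density $\alpha-\alpha'$, with labeled copies of $\mathbf T(\alpha)$ below them. The enlarged tree has the law of $\mathbf T(\alpha)$, so any rule for density $\alpha$ can be run on it. Discarding the extra clauses does not increase the energy. $\square$

*Proof of Corollary 3.4.* Use the same fields for all hybrids, and let $x^\omega$ minimize $H^u_{G^\omega}$. If $d(\omega,\omega')\le\eta$, the two energy functions differ uniformly by at most $\alpha\eta+o(1)$. So $x^{\omega'}$ is within $2\alpha\eta+o(1)$ of optimal for $H^u_{G^\omega}$.

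For each $\delta$, the hypothesis therefore gives $\eta$ such that this family is w.h.p. $(\eta,\delta)$-continuous, for all $K,L$. Since $\min H_G$ is concentrated, the energy of the family is w.h.p. at most $\mathbf E\min H_G+\kappa+o(1)$. The claim follows from Theorem 3.1(b). $\square$

## Appendix A. Estimates for the random pool

Fix $K$ and $L$. The local limit of the pool is the Galton–Watson factor tree in which each variable has $\mathrm{Poisson}(\alpha p(\varphi)/L)$ child clauses for each position, cost $\varphi$, block and version.

Balls around two random variables converge to independent copies of the limit, and ball sizes have bounded moments of every order. Let $\Psi(v)$ be a function of the isomorphism class of a ball of fixed radius in the pool, with its costs, blocks and versions. If $\Psi$ is bounded by a polynomial in the size of the ball, Chebyshev's inequality gives
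$$\frac1n\sum_v\Psi(v)\longrightarrow\text{the mean of }\Psi\text{ on the limit tree, in probability.} \tag{A.1}$$

For a type $\tau=(j,\varphi)$, put $\lambda_\tau=K\alpha p(\varphi)/L$. We write $\lambda_a$ when $\tau$ is the type of $a$. Counting copies according to the image of one variable, (A.1) shows that w.h.p.
$$|\operatorname{Hom}(U)|=(1+o(1))\,n\prod_{a\in U}\lambda_a\qquad\text{for every pattern }U. \tag{A.2}$$

**Lemma A.1.** *For all $L$ and $\theta>0$, and all sufficiently large $K$, the pool is w.h.p. $\theta$-regular.*

*Proof.* Fix a small $\gamma>0$. Call a copy of $U$ *good* if, for each of its variables, each type $\tau$ and each position, at most $(1+\gamma)\lambda_\tau$ pool clauses of type $\tau$ have that variable in that position.

In the limit tree, seen from a copy of $U$, each of these counts is a $\mathrm{Poisson}(\lambda_\tau)$ variable plus at most one. Since $\lambda_\tau\to\infty$ with $K$, (A.1) shows that for large $K$, w.h.p. at least a $1-\gamma$ fraction of the copies are good.

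By (A.2), random extension from a uniform copy of $I$ produces any given good copy with probability at least
$$\frac{1}{|\operatorname{Hom}(I)|}\prod_{a\in U\setminus I}\frac1{(1+\gamma)\lambda_a}\ \ge\ \frac{(1-o(1))(1+\gamma)^{-L}}{|\operatorname{Hom}(U)|}.$$
This gives (R1) when $\gamma$ is small enough.

For (R2), multilinearity reduces the claim to the $2^{kn}$ choices of indicator functions. W.h.p. there are at least $\lambda_\tau n/2$ clauses of type $\tau$. Given the types, their variables are independent and uniform. By Hoeffding's inequality, the conditional probability that (R2) fails for $\tau$ is at most $2^{kn+1}\exp(-\theta^2\lambda_\tau n)$. This tends to zero for large $K$. $\square$

**Lemma A.2.** *Fix $R$ and $\gamma\in(0,1)$. For large $L$ and $K$, w.h.p.:*

**(a)** *the quantities $\beta_1,\beta_2$ in (4.2) are at most $\gamma$;*

**(b)** *the experiments (E1) and (E2) are within total variation $\gamma$.*

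*Proof.* In the limit tree, the component of the root in $G^\omega$ is $\mathbf T(\alpha)$ with independent uniform blocks. Condition on $\omega$ and on this component, and let $A$ be a finite set of its variables. The versions $i\ne\omega_j$ of block $j$ avoid $A$ independently, each with probability $\exp(-k\alpha|A|/L)$. So the fraction $\rho_j(A)$ of versions that avoid $A$ satisfies
$$\rho_j(A)\longrightarrow\exp(-k\alpha|A|/L)\quad\text{in probability as }K\to\infty. \tag{A.3}$$

(a) By (A.1) and (A.3), as $n\to\infty$ and then $K\to\infty$, the quantity $\beta_1$ is asymptotically at most the probability that $k\alpha|V_R(o)|\ge L/2$ in $\mathbf T(\alpha)$. This tends to zero as $L\to\infty$.

The component of the root in $G^\omega\cup G^{\omega'}$ can be coupled as a subtree of $\mathbf T(2\alpha)$ with independent uniform blocks. Let $W$ be the number of clauses in the ball of radius $R+1$ of the latter tree. Given $W$, two of these clauses share a block with probability at most $W^2/L$. The limit of $\beta_2$ is therefore at most $\mathbb E W^3/L$.

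(b) Choose $M$ so that the ball $B_{R+1}(o)$ of $\mathbf T$ has more than $M$ variables with probability less than $\gamma/4$. Consider a possible outcome $(U,\pi)$ of (E1) in which $U$ has at most $M$ variables. Let $c\le M$ be its number of clauses, and let $U^\circ$ be the set of its variables at distance at most $R$ from the root.

By (A.2), experiment (E2) gives this outcome with probability
$$P_2=\frac{\exp(-k\alpha|U^\circ|)}{|\operatorname{Hom}(U)|}\prod_{a\in U}\frac{\alpha p(\varphi_a)}L=(1+o(1))\,\frac{\exp(-k\alpha|U^\circ|)}{nK^c}.$$

In (E1) the outcome determines $v$ and $c$ coordinates of $\omega$. It also requires every other coordinate to avoid $\pi(U^\circ)$. Its probability therefore satisfies
$$P_1\le\frac1{nK^c}\prod_{j\text{ not used in }U}\rho_j(\pi(U^\circ)).$$

Call the outcome *typical* if this last product is at most $(1+\gamma/8)\exp(-k\alpha|U^\circ|(1-c/L))$. Failures and patterns with more than $M$ variables are not typical. By (A.1) and (A.3), for large $L$ and $K$, w.h.p. (E1) produces a typical outcome with probability at least $1-\gamma/2$.

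For large $L$, typical outcomes satisfy
$$P_1\le(1+\gamma/8+o(1))\exp(k\alpha M^2/L)\,P_2\le(1+\gamma/2)P_2 .$$
Summing $(P_1-P_2)_+$ over all outcomes proves (b). $\square$
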